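\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate,algorithm,algpseudocode}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\normal}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Go}{G_{\circ}}
\newcommand{\Gb}{\overline{G}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\E}{\mathop{\mathbf{E}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}
\newtheorem{definition}{Definition}

\title{Robustly Learning Mixtures of Gaussians:\\ Optimal Error in Polynomial Time}
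\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider learning a mixture of $k$ Gaussians in $\R^d$ when an $\eps$-fraction of the data has been added by an adversary. For every fixed $k$ and $\gamma>0$, we give a polynomial-time algorithm that uses $d^{O(1)}/\eps^2$ samples and outputs a density within total variation distance $(1+\gamma)\eps$ of the mixture. The components may overlap, have arbitrarily small weights, and have unknown, exponentially ill-conditioned covariances. The error is optimal, including its leading constant: even with unlimited samples and time, no constant below $1$ is possible for all $k$.

The best previous polynomial-time guarantees were $\eps^{c_k}$ for general mixtures, and $\eps\log^{C_k}(1/\eps)$ for well-conditioned mixtures with weights bounded below. For a single Gaussian of unknown covariance, the algorithm of Diakonikolas, Kamath, Kane, Li, Moitra and Stewart achieves error $O(\eps)$ in time quasi-polynomial in $1/\eps$.
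\end{abstract}

\section{Introduction}

\subsection{Background}

Huber \cite{Hub64} asked how well a distribution can be estimated when an $\eps$-fraction of the data consists of arbitrary outliers. If computation is free, the answer for the usual parametric families is total variation error $\Theta(\eps)$, in any dimension. Since \cite{DKKLMS16,LRV16}, a main goal of algorithmic robust statistics has been to match this answer in polynomial time.

Diakonikolas, Kamath, Kane, Li, Moitra and Stewart \cite{DKKLMS18} came close for a single Gaussian. Against an adversary who adds points, they obtained error $O(\eps)$. Their running time is polynomial when the covariance is known. In general it contains a factor $(1/\eps)^{O(\log^4 1/\eps)}$, and they asked whether this can be made polynomial. The restriction to added points matters. If the adversary may also delete points, error $O(\eps)$ is out of reach of efficient Statistical Query algorithms \cite{DKS17}.

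Mixtures of Gaussians have been the central test case for the area, and much less is known for them. After results for clusterable mixtures \cite{BK20,DHKK20} and for two components \cite{Kan21}, Liu and Moitra \cite{LM21} and Bakshi et al.\ \cite{BDJKKV22} showed that mixtures of $k$ Gaussians are robustly learnable for each fixed $k$. The latter work allows arbitrary mixtures and has error $O(\eps^{c_k})$, for a small exponent $c_k>0$. Liu and Moitra \cite{LM22} then obtained error $\eps\log^{O(1)}(1/\eps)$, assuming that all weights exceed a constant and all directional variances are within a polylogarithmic factor of $1$. These algorithms tolerate deletions, but we know of no better published bounds when points are only added, even for $k=2$.

There are two obstacles to error $O(\eps)$. First, two mixtures can be $\eps$-close although their components are $\eps^{O(1/k)}$ apart \cite{MV10}, so the components cannot be learned to the accuracy we want. Second, a component of weight comparable to $\eps$ must be accounted for. It may be no heavier than the outliers, and it may be hidden beneath a much heavier component.

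\subsection{Our Results and Techniques}

Call a Gaussian $\normal(\mu,\Sigma)$ \emph{$\kappa$-bounded} if $|\mu|\le\kappa$ and $\kappa^{-1}I\preceq\Sigma\preceq\kappa I$, where $\kappa\ge2$. The sample size will not depend on $\kappa$. The running time depends on $\log\kappa$, which plays the role of the bit length of the parameters.

\begin{theorem}\label{thm:main}
For every $k\ge1$ and $\gamma>0$ there are a constant $C$ and an algorithm with the following guarantee. Let $M$ be any mixture of $k$ Gaussians in $\R^d$, each $\kappa$-bounded. Given $\kappa$, $\eps\in(0,1/2]$, and an $\eps$-corrupted sample from $M$ (Definition~\ref{def:model}) of size $n\ge d^C/\eps^2$, the algorithm runs in time $\poly(n,\log\kappa)$ and outputs a density $H$ that, with probability at least $0.9$, satisfies
\[
\dtv(H,M)\le(1+\gamma)\,\eps .
\]
\end{theorem}

In Appendix~\ref{app:lb} we show that no estimator can guarantee error $(1-3/k)\eps$ when $\eps\le1/k$. So the leading constant $1$ is the best one valid for all $k$. The dependence on $\eps$ in the sample size is also the natural one: on clean data, the theorem gives the parametric rate $d^{O(1)}/\sqrt n$ in polynomial time.

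The density $H$ is proportional to the positive part of an explicit \emph{polynomial mixture} $\sum_i h_iQ_i$. Here there are constantly many Gaussians $Q_i$, and the $h_i$ are polynomials of constant degree. One can sample from $H$ to any inverse polynomial accuracy. Thus our learner is improper, as is that of \cite{LM22}. If the components are not too close, we can also output a Gaussian mixture, with a larger constant in the error.

\begin{corollary}\label{cor:proper}
For every $k$ there are constants $C,L$ such that, if the components in Theorem~\ref{thm:main} are at pairwise total variation distance at least $\sigma$, then with the same resources and success probability we can find a mixture of $k$ Gaussians within total variation distance $C\sigma^{-L}\eps$ of $M$.
\end{corollary}

The case $k=1$ answers the question of \cite{DKKLMS18}. The exponents in our bounds depend on $k$ and $\gamma$. Some dependence on $k$ is unavoidable for Statistical Query algorithms \cite{DKS17}. Ours is not explicit, since one step uses the Hilbert basis theorem.

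\paragraph{Following the heat flow.}
Adding independent $\normal(0,tI)$ noise to every data point gives a corrupted sample from another Gaussian mixture. For very large $t$, this mixture is essentially $\normal(0,tI)$. We decrease $t$ to $0$ in small steps, so that we always start from a good hypothesis. This replaces the clustering stage of earlier algorithms. We must then reduce the error of a good hypothesis while keeping its complexity bounded.

\paragraph{Correction.}
Let $F$ be the current hypothesis. The residual, data minus $F$, consists of the error $f$ of the hypothesis, a \emph{nonnegative} measure of outliers, and sampling noise. We filter the residual and then smooth it. Smoothing barely changes $f$, and it preserves the sign and mass of the outliers. The result is a function $g$ that nearly dominates $f$ and exceeds it in mass by about $\eps$ at most. This one-sided argument is the source of the constant $1$. Filtering makes it possible to carry out the smoothing with polynomials of degree independent of $\eps$.

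\paragraph{Compression.}
Correction increases the degree of the hypothesis. To bring the degree back down, we locate each component of weight $w\gg\eps$ to accuracy $(\eps/w)^{c_k}$, and expand around these locations. This step does not use the data. Correction and compression both rely on a dimension-free bound on cancellation in polynomial mixtures. Together they give error $O_k(\eps)$.

\paragraph{Light components.}
A component of weight $\Theta(\eps)$ that the hypothesis misses makes up a constant fraction of $g$. Since $g$ is explicit, we can sample from it and locate the component roughly with the list-decoding algorithm of Ivkov and Kothari \cite{IK22}. Rough locations are all that correction needs. A second pass along the heat flow then gives error $(1+\gamma)\eps$.

\subsubsection*{More Related Work}

Polynomial mixtures as hypotheses, the generating function of Hermite moments, and the differential operators in Lemma~\ref{lem:onedim} come from \cite{LM21,LM22}. Our Theorem~\ref{thm:structure} plays the role of the strong observability theorem of \cite{LM22}, without its logarithmic losses or regularity assumptions. Its proof uses the Bautin ideal method of Fran\c{c}oise and Yomdin \cite{FY97}. Gatmiry, Kelner and Lee \cite{GKL24} maintain warm starts over decreasing noise levels to learn spherical mixtures from clean data. Filters that control the squares of all low-degree polynomials appear in \cite{DKS18,GSSV24}, and stationary points of nonconvex objectives are used for robust estimation in \cite{CDGS20}. Our noise stability bound adapts an argument of Kane \cite{Kan11}.

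Diakonikolas, Kane, Pensia and Pittas \cite{DKPP23} obtain error $O(\eps)$ in almost linear time for a Gaussian of identity covariance and for linear regression. He and Cheng \cite{HC26} attain the parametric rate in polynomial time for clean Gaussian location mixtures.

\subsection{Organization}

Section~\ref{sec:prelims} contains preliminaries, and Section~\ref{sec:structure} bounds cancellation in polynomial mixtures. Sections~\ref{sec:correct} and~\ref{sec:compress} give the correction and compression steps. Section~\ref{sec:track} combines them to obtain error $O_k(\eps)$, and Section~\ref{sec:full} proves Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelims}

We assume $d\ge2$. All Gaussians are nonsingular and are identified with their densities, and $\Go=\normal(0,I)$. We write $\|f\|_1=\int|f|$ for the Lebesgue norm, $f_+=\max(f,0)$, and $|\cdot|$ for the Euclidean norm. The norm $\|\cdot\|_{L^s}$ is taken under the standard Gaussian unless another measure is shown.

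A \emph{constant} may depend on fixed parameters such as $k,K,m,R,\gamma$, but never on $d,n,\eps,\delta,\kappa$ or the particular mixture. The letter $C$ denotes a constant that may change between occurrences. Algorithms use unit-cost real arithmetic and can draw Gaussian samples. A subroutine succeeds \emph{with high probability} if its failure probability can be made an arbitrary inverse polynomial in polynomial time. Each routine makes polynomially many calls, so we analyze it assuming that all of them succeed.

We use two standard facts about a real or complex polynomial $p\neq0$ of degree $r\ge1$. They are hypercontractivity \cite{OD14} and anti-concentration \cite{CW01}:
\[
\|p\|_{L^s}\le s^{r/2}\|p\|_{L^2}\quad(s\ge2),\qquad
\Pr\big[|p|\le\lambda\|p\|_{L^2}\big]\le Cr\lambda^{1/r}.
\]

\subsection{The Additive Contamination Model}

The following model is called strong contamination in \cite{DKKLMS18}.

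\begin{definition}\label{def:model}
An \emph{$\eps$-corrupted sample} of size $n$ from $M$ consists of $(1-\eps)n$ independent draws from $M$, the inliers, and $\eps n$ further points chosen by an adversary who has seen them. The points are presented in random order.
\end{definition}

Surplus inliers may be regarded as outliers, so $\eps$ need only be an upper bound. In particular the model covers independent samples from Huber's model, with a factor $1+o(1)$ in $\eps$.

Write $M=\sum_{j\le k}v_jG_j$, with $G_j=\normal(\mu_j,\Sigma_j)$. For $t\ge0$ and $I\subseteq[k]$ put
\[
w_j=(1-\eps)v_j,\qquad G_{j,t}=G_j*\normal(0,t I_d),\qquad M^I_t=\sum_{j\in I}w_jG_{j,t}.
\]

\subsection{Deterministic Regularity Conditions}

For each data point $X_l$ we draw $Z_l\sim\Go$, once and for all. Let $P_t$ be the uniform distribution on the points $X_l+\sqrt t\,Z_l$. Given $I$, let $B$ be the part of $P_t$ that comes from outliers or from components outside $I$. Define the sampling error $E$ by
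\begin{equation}\label{eq:decomp}
P_t=M^I_t+B+E,\qquad B\ge0 .
\end{equation}
The total mass of $B$ does not depend on $t$. We denote it by $\eps_I$.

\begin{definition}
The sample is \emph{$b$-good} if $|\int h\,dE|\le\eps d^{-b}$ for all $t$, all $I$, and all $h:\R^d\to[-1,1]$ computed by a circuit of size $d^b$ with arbitrary real constants and gates for arithmetic, exponentiation and comparison.
\end{definition}

Taking $h=1$, a $b$-good sample satisfies
\begin{equation}\label{eq:epsI}
\eps_I\le\eps+\sum_{j\notin I}w_j+\eps d^{-b}.
\end{equation}

\begin{lemma}\label{lem:good}
For every $b$ there is a constant $C$ such that a sample of size $n\ge d^C/\eps^2$ is $b$-good with probability at least $0.99$.
\end{lemma}

The proof is in Appendix~\ref{app:prelims}. Goodness is the only property of the data that we use, so the same sample serves for all steps.

\subsection{Distances Between Gaussians}

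For $G=\normal(\mu,\Sigma)$ let
\[
\Gamma_G=\begin{pmatrix}1&\mu^T\\ \mu&\Sigma+\mu\mu^T\end{pmatrix},\qquad
\dist(G,G')=\big\|\log\big(\Gamma_G^{-1/2}\Gamma_{G'}\Gamma_G^{-1/2}\big)\big\|_F .
\]
This is the restriction of the Riemannian metric on positive definite matrices \cite[Chapter~6]{Bha07}. It is invariant under affine changes of coordinates. Unless we say otherwise, distances between Gaussians refer to this metric. The next lemma is also proved in Appendix~\ref{app:prelims}.

\begin{lemma}\label{lem:metric}
Let $G=\normal(\mu,I+S)$ and $G'=\normal(\mu',I+S')$.
\begin{enumerate}[(a)]
\item If both are within $R$ of $\Go$, then $\dist(G,G')$, $\|\Gamma_G-\Gamma_{G'}\|_F$ and $|\mu-\mu'|+\|S-S'\|_F$ agree up to factors depending only on $R$.
\item If $G$ is within $R$ of $\Go$, then $\int G^{1+a}\Go^{-a}\le C$ for constants $a>0$ and $C$ depending only on $R$. Consequently $\|p\|_{L^s(G)}\le C\|p\|_{L^2}$ when $s$ and $\deg p$ are constant.
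\item We have $\|G-G'\|_1\le C\dist(G,G')$ for an absolute constant $C$. If $\dist(G,G')>R$, then $\int\min(G,G')\le\omega(R)$, where $\omega$ is independent of $d$ and $\omega(R)\to0$ as $R\to\infty$.
\end{enumerate}
\end{lemma}

\begin{fact}\label{fact:gap}
Take at most $K$ points in a metric space, and positive scales $\rho_0,\dots,\rho_{K^2}$ with $\rho_{i+1}\ge2\rho_i$. For some $i<K^2$, the points split into groups of diameter at most $\rho_i$, at mutual distance more than $\rho_{i+1}$.
\end{fact}

Indeed, some interval $(\rho_i,\rho_{i+1}]$ contains no pairwise distance. For this $i$, being within $\rho_i$ is an equivalence relation.

\section{Cancellation in Polynomial Mixtures}\label{sec:structure}

Let $\cF(K,m)$ be the set of sums $f=\sum_ih_iG_i$ with at most $K$ terms, where the $G_i$ are Gaussians and the $h_i$ are real polynomials of degree at most $m$. No signs are prescribed. We always regard $f$ as given with such a representation. We write $\Gb$ for the average of its Gaussians, and $f_J=\sum_{i\in J}h_iG_i$. In this section we prove:

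\begin{theorem}\label{thm:structure}
For all $K,m$ and $\beta\in(0,1/2]$ there are constants $C,R$ such that every $f\in\cF(K,m)$ has the following properties.
\begin{enumerate}[(i)]
\item $\int f^2/\Gb\le C\|f\|_1^2$.
\item The terms of $f$ split into groups $J$ whose Gaussians have diameter at most $R$, and $\R^d$ splits into corresponding sets $A_J$, so that
\[
\sum_J\|f_J\|_1\le2\|f\|_1,\qquad \sum_J\int_{A_J^c}|f_J|\le\beta\|f\|_1 .
\]
\end{enumerate}
\end{theorem}

By (i), if $|h|\le1$ we can estimate $\int hf$ to error $\xi\|f\|_1$ by averaging $hf/\Gb$ over $\poly(1/\xi)$ samples from $\Gb$. We use this without further comment.

\subsection{The Generating Function}

Let $\phi_{\mathbf a}$ be the orthonormal Hermite polynomials. For $y\in\CC^d$ define
\[
\cB f(y)=\int f(x)e^{x^Ty-y^Ty/2}\,dx=\sum_{r\ge0}f^{[r]}(y),\qquad
f^{[r]}(y)=\sum_{|\mathbf a|=r}\Big(\int f\phi_{\mathbf a}\Big)\frac{y^{\mathbf a}}{\sqrt{\mathbf a!}} .
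\]
We take $y$ to be a standard complex Gaussian, which makes the monomials $y^{\mathbf a}/\sqrt{\mathbf a!}$ orthonormal. Hence $\|f^{[r]}\|_{L^2}$ is the Euclidean norm of the degree-$r$ Hermite coefficients of $f/\Go$. In particular,
\begin{equation}\label{eq:dual}
\|f^{[r]}\|_{L^2}=\int fq\quad\text{for some polynomial $q$ of degree $r$ with }\|q\|_{L^2}=1 .
\end{equation}
For $z=(a,b)\in\CC^2$ let $e_z(\zeta)=e^{a\zeta+b\zeta^2}$. If $G=\normal(\mu,I+S)$, completing the square gives
\begin{equation}\label{eq:gen}
\cB(hG)(\zeta y)=\tilde h(\zeta y)\,e_{z_G(y)}(\zeta),\qquad z_G(y)=\big(\mu^Ty,\ y^TSy/2\big),
\end{equation}
where $\tilde h$ is a polynomial with $\deg\tilde h\le\deg h$. Moreover,
\begin{equation}\label{eq:zdist}
\E|z_G(y)-z_{G'}(y)|^2=|\mu-\mu'|^2+\tfrac12\|S-S'\|_F^2 .
\end{equation}
We write $\|p\|_*$ for the sum of the absolute values of the coefficients of a polynomial. For a power series in $\zeta$, we write $\|\cdot\|_{*,L}$ for this sum taken up to degree $L$.

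\subsection{Nearby Components}

We first show that a tight cluster behaves like a single Gaussian times a polynomial, however much its terms cancel.

\begin{lemma}\label{lem:near}
For all $K,m$ there are constants $N,C$ and $\rho_*>0$ such that the following hold for $\rho\le\rho_*$.
\begin{enumerate}[(a)]
\item If all Gaussians of $f\in\cF(K,m)$ are within $\rho$ of $\Go$, then some polynomial $p$ of degree at most $N$ satisfies $\|f/\Go-p\|_{L^2}\le C\sqrt\rho\,\|p\|_{L^2}$.
\item If $\dist(G,\Go)\le\rho$, then some polynomial $h$ of degree at most $m$ satisfies $\|G-h\Go\|_1\le C\rho^{m/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define polynomials $U_r$ in the variables $a_i,b_i,c_{il}$ by
\[
\sum_{i\le K}\Big(\sum_{l\le m}c_{il}\zeta^l\Big)e^{a_i\zeta+b_i\zeta^2}=\sum_{r\ge0}U_r\zeta^r .
\]
Each $U_r$ is linear in the $c_{il}$ and has degree at most $r+1$. It is homogeneous of weight $r$ when $a_i,b_i,c_{il}$ have weights $1,2,l$. Its coefficients are nonnegative, so setting all variables to $1$ and $\zeta=\sqrt r$ gives $\|U_r\|_*\le C^rr^{-r/2}$ for $r\ge1$.

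By the Hilbert basis theorem there is an $N=N(K,m)$ such that $U_0,\dots,U_N$ generate the ideal generated by all the $U_r$. We claim that, for $r>N$,
\begin{equation}\label{eq:division}
U_r=\sum_{l\le N}g_{rl}U_l\qquad\text{with}\quad\|g_{rl}\|_*\le C^rr^{-r/2}.
\end{equation}
Fix a monic Gr\"obner basis of the ideal for a lexicographic order. Assign values $x_1\gg x_2\gg\dots\gg1$ to the variables in that order. Call the sum of the absolute values of the terms of a polynomial at this point its \emph{size}. If the values are spread out enough, the non-leading terms of each basis element have total size at most half that of its leading term. Now divide $U_r$ by the basis. A step that cancels a term of size $x$ lowers the size of the remainder by at least $x/2$, and raises the size of one quotient by at most $x$. So the quotients have total size at most $2x_1^{r+1}\|U_r\|_*$. Size dominates $\|\cdot\|_*$, and each basis element is a fixed polynomial combination of $U_0,\dots,U_N$. This proves \eqref{eq:division}. By homogeneity we may keep only those terms of $g_{rl}$ that involve no $c$-variable and have weight $r-l$.

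Now substitute $(a_i,b_i)=z_{G_i}(y)$, and let $c_{il}$ be the degree-$l$ part of $\tilde h_i(y)$. By \eqref{eq:gen}, $U_r$ becomes $f^{[r]}(y)$. Each $a_i$ and $b_i$ has $L^2$ norm at most $C\rho\le1$. A monomial of weight $j\le r$ in these variables has between $j/2$ and $j$ factors. By H\"older's inequality and hypercontractivity, its $L^4$ norm is at most $(4r)^{j/2}(C\rho)^{j/2}$. Therefore $\|g_{rl}\|_{L^4}\le C^r\rho^{(r-N)/2}$, and
\[
\|f^{[r]}\|_{L^2}\le C^r\rho^{(r-N)/2}\sum_{l\le N}\|f^{[l]}\|_{L^2}\qquad(r>N).
\]
For small $\rho_*$ all covariances are below $2I$, so $f/\Go\in L^2$. Let $p$ be its Hermite expansion up to degree $N$. Summing the last bound over $r>N$ proves (a).

The same monomial estimate, applied to the coefficients of $e^{a\zeta+b\zeta^2}$, gives $\|G^{[r]}\|_{L^2}\le(C\sqrt\rho)^r$. Summing over $r>m$ proves (b).
\end{proof}

\subsection{Separated Components}

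\begin{lemma}\label{lem:onedim}
For all $K,m$ there is an integer $L=L(K,m)\ge1$ with the following property. Let $p_i$ be at most $K$ univariate polynomials of degree at most $m$. Let $z_i\in\CC^2$ satisfy $|z_i|\le R$, and $|z_i-z_1|\ge\sigma$ for $i\ne1$, where $0<\sigma\le1$. Then, for a constant $C=C(K,m,R)$,
\[
\|p_1\|_*\le C\sigma^{-L}\Big\|\sum_ip_ie_{z_i}\Big\|_{*,L}.
\]
\end{lemma}

\begin{proof}
For $z=(a,b)$ let $D_zp=p'+(a+2b\zeta)p$. We first show that
\begin{equation}\label{eq:D}
\|p\|_*\le C\sigma^{-(r+2)}\|D_zp\|_*\qquad\text{if }\deg p\le r\text{ and }\sigma\le|z|\le2R .
\end{equation}
By comparing degrees, $D_z$ is injective on polynomials when $z\ne0$. So by compactness $\|p\|_*\le C\|D_zp\|_*$ whenever $|a|+|b|^{1/2}=1$. In general put $\lambda=|a|+|b|^{1/2}\in[\sigma/2,C]$ and $\tilde p(\zeta)=p(\zeta/\lambda)$. Then $D_{(a/\lambda,b/\lambda^2)}\tilde p=\lambda^{-1}(D_zp)(\zeta/\lambda)$, and \eqref{eq:D} follows.

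We now use induction on $K$. For $K=1$, multiply by $e_{-z_1}$ and take $L=m+1$. For $K>1$, apply $D_{-z_K}^{m+1}$ to the sum. Since $D_{-z_K}(pe_z)=(D_{z-z_K}p)e_z$, this kills the last term. It replaces every other $p_i$ by $D_{z_i-z_K}^{m+1}p_i$, which has degree at most $2m+1$. Also $\|D_{-z_K}^{m+1}F\|_{*,L}\le C\|F\|_{*,L+m+1}$ for any series $F$. The induction hypothesis and \eqref{eq:D} give the claim, with $L(K,m)=L(K-1,2m+1)+2(m+1)^2$.
\end{proof}

\begin{lemma}\label{lem:sep}
If the Gaussians of $f=\sum_ip_iG_i\in\cF(K,N)$ have pairwise distances in $[\sigma,R]$, where $\sigma>0$, then $\sum_i\|p_i\|_{L^2(G_i)}\le C\|f\|_1$ for a constant $C=C(K,N,\sigma,R)$.
\end{lemma}

\begin{proof}
Assume that $\|p_1\|_{L^2(G_1)}=1$ is the largest of the norms, and that $G_1=\Go$. Then $z_{G_1}=0$ and $\|\tilde p_1\|_{L^2}=1$. Let $L=L(K,N)$. By \eqref{eq:zdist}, Lemma~\ref{lem:metric}(a), anti-concentration and Markov's inequality, some $y$ satisfies all of
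\[
|\tilde p_1(y)|\ge1/C,\qquad 1/C\le|z_{G_i}(y)|\le C\quad(i\ne1),\qquad |f^{[r]}(y)|\le C\|f^{[r]}\|_{L^2}\quad(r\le L).
\]
Apply Lemma~\ref{lem:onedim} to $\cB f(\zeta y)$. It shows that $\|f^{[r]}\|_{L^2}\ge1/C$ for some $r\le L$. With $q$ as in \eqref{eq:dual},
\[
1/C\le\Big(\int fq\Big)^2\le\|f\|_1\int|f|q^2\le\|f\|_1\sum_i\|q\|^2_{L^4(G_i)}\le C\|f\|_1 ,
\]
where the last step is Lemma~\ref{lem:metric}(b).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:structure}}

We first prove (i) when the Gaussians have diameter at most $R$, with a constant $C_R$ that depends on $R$. Choose the scales of Fact~\ref{fact:gap} from the top down. Take $\rho_{K^2}=\rho_*$, and take each $\rho_i$ sufficiently small in terms of $\rho_{i+1}$. In each resulting group $J$ pick a Gaussian $G_J$. Let $p_J$ be the polynomial that Lemma~\ref{lem:near}(a) gives for $f_J/G_J$, and put $T=\sum_J\|p_J\|_{L^2(G_J)}$. By Lemma~\ref{lem:sep}, for a constant $C'$ that depends on $\rho_{i+1}$ but not on $\rho_i$,
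\[
T\le C'\Big\|\sum_Jp_JG_J\Big\|_1\le C'\big(\|f\|_1+C\sqrt{\rho_i}\,T\big).
\]
We choose $\rho_i$ so that $C'C\sqrt{\rho_i}\le1/2$, and obtain $T\le2C'\|f\|_1$. Since $\int f_J^2/\Gb\le K\int f_J^2/G_J\le CT^2$, the bound $\int f^2/\Gb\le C_R\|f\|_1^2$ follows.

For the general case choose new scales from the bottom up. Take $\rho_0=1$, and take $\rho_{i+1}\ge2\rho_i$ so large that $C_{\rho_i}K\omega(\rho_{i+1})\le\beta^2/4$. Form the groups of Fact~\ref{fact:gap}. Let $A_J$ be the set on which the largest of the Gaussian densities belongs to $J$, breaking ties in a fixed order. By Lemma~\ref{lem:metric}(c), each Gaussian of $J$ gives $A_J^c$ mass at most $K\omega(\rho_{i+1})$. By Cauchy--Schwarz and the case already proved, $\int_{A_J^c}|f_J|\le\frac\beta2\|f_J\|_1$. Hence
\[
\|f\|_1\ge\sum_J\Big(\int_{A_J}|f_J|-\int_{A_J^c}|f_J|\Big)\ge(1-\beta)\sum_J\|f_J\|_1 .
\]
This proves (ii) with $R=\rho_{K^2}$. Applying the bounded case to each $f_J$ and summing proves (i). \qed

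\section{Correcting a Hypothesis}\label{sec:correct}

In this section we use the data to improve a hypothesis. The algorithm is given \emph{reference} Gaussians, which only need to be within a constant distance of the components.

\begin{theorem}\label{thm:correct}
For all $k,K,m,R$ and $\gamma\in(0,1)$ there are constants $N\ge m$ and $b$, and a polynomial-time algorithm \textsc{Correct}, with the following guarantee. Its input is $P_t$ for a $b$-good sample, a number $\delta\ge\eps$, a hypothesis $F\in\cF(k,m)$, and at most $K$ references $Q_i$ that include the Gaussians of $F$. Suppose that for some unknown $I\subseteq[k]$,
\begin{itemize}
\item each $G_{j,t}$ with $j\in I$ is within $R$ of a reference, and
\item $\eps_I\le\delta$, and the error $f=M^I_t-F$ satisfies $\|f\|_1\le\delta$.
\end{itemize}
Then with high probability the algorithm returns $g=\sum_ih_iQ_i$, with $\deg h_i\le N$, such that
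\[
\|(f-g)_+\|_1\le\gamma\delta\qquad\text{and}\qquad\int g\le\int f+\eps_I+\gamma\delta .
\]
In particular, $\|g-f\|_1\le\eps_I+3\gamma\delta$.
\end{theorem}

Put $Q=\sum_iQ_i$, $\pi_i=Q_i/Q$ and $u=f/(\delta Q)$. We treat each reference separately. Fix $i$, and choose coordinates in which $Q_i=\Go$. By \eqref{eq:decomp}, the known signed measure $\cR=\pi_i(P_t-F)/\delta$ satisfies
\begin{equation}\label{eq:residual}
\cR=u\Go+\pi_iB/\delta+\pi_iE/\delta .
\end{equation}
Let $\Pi_j$ be the projection onto Hermite polynomials of degree $j$, and let $T_\rho=\sum_j\rho^j\Pi_j$ be the Gaussian noise operator. For independent $X,Y\sim\Go$ put $X_\theta=X\cos\theta+Y\sin\theta$. Then $T_{\cos\theta}h(X)=\E[h(X_\theta)\mid X]$.

\subsection{The Error is Stable Under Noise}

\begin{lemma}\label{lem:stable}
There are constants $r\in(1,2)$ and $C_0$ with $\|u\|_{L^r}\le C_0$. Moreover, for every $\gamma'>0$ there is a constant $\rho\in(0,1)$ with $\|T_\rho u-u\|_{L^1}\le\gamma'$.
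\end{lemma}

\begin{proof}
Let $\Gb$ be the average of the Gaussians of $f\in\cF(2k,m)$, and write
\[
u=\frac{f}{\delta\sqrt{\Gb Q}}\cdot\sqrt{\Gb/Q}.
\]
The first factor has bounded norm in $L^2(Q)$, by Theorem~\ref{thm:structure}(i). Every Gaussian of $f$ is within $R$ of a reference, so the second has bounded norm in $L^{2+2a}(Q)$, by Lemma~\ref{lem:metric}(b). H\"older's inequality gives the first claim, with $1/r=1/2+1/(2+2a)$.

For $\lambda\in\R$, the sign of $u(X_\theta)-\lambda$ is that of $(f-\lambda\delta Q)(X_\theta)$. As a function of $\theta$, the latter has the form $\sum_{l\le K'}p_le^{q_l}$. Here $K'\le2k+K$, and $p_l,q_l$ are trigonometric polynomials of degrees at most $m$ and $2$.

Such a function either vanishes identically or has at most $Z(K',m)$ zeros in a period. We prove this by induction, starting from $Z(1,m)=2m$. Discard zero terms, divide by $p_{K'}e^{q_{K'}}$, and differentiate. The result is $p_{K'}^{-2}$ times a function of the same form, with $K'-1$ terms and degree at most $2m+2$. If that function vanishes identically, the original is a multiple of its last term. Otherwise Rolle's theorem, applied between the zeros of $p_{K'}$, gives $Z(K',m)\le Z(K'-1,2m+2)+4m+1$.

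The pair $(X_\alpha,X_{\alpha+\theta})$ has the same law for every $\alpha$. Averaging over $\alpha$, the probability that exactly one of $u(X_0)$ and $u(X_\theta)$ exceeds $\lambda$ is at most $Z\theta/(2\pi)$. Integrate this over $\lambda\in[-T,T]$, and use $\E(|u|-T)_+\le C_0^rT^{1-r}$. We obtain
\[
\|T_{\cos\theta}u-u\|_{L^1}\le\E|u(X_\theta)-u(X_0)|\le TZ\theta+2C_0^rT^{1-r}.
\]
Choose $T$ large, and then $\theta$ small.
\end{proof}

For the rest of the section let $r'=r/(r-1)$ and $s=2r'$.

\subsection{Filtering the Residual}

Let $\eta,\tau\in(0,1]$ and $N$ be constants, to be chosen later. Let $\phi(x)\in\R^D$ be the vector of orthonormal Hermite polynomials of degree at most $N$. For a matrix $A\succeq0$ with $\tr A=\eta$, define
\[
q_A=\phi^TA\phi,\qquad \psi_A=\mathbf 1\big[|\phi|^2\le D/\eta\big]\,e^{-q_A},\qquad \Sigma_A=\int\psi_A\,\phi\phi^T\,d\cR .
\]
Our filter is an approximate stationary point of the retained mass $\int\psi_A\,d\cR$. It may discard a constant fraction of the inliers. This is harmless, because the same weights are applied to the hypothesis.

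\begin{lemma}\label{lem:filter}
Let $b$ be a sufficiently large constant. In polynomial time and with high probability we can find $\psi=\psi_A$ such that, for all polynomials $p,p'$ of degree at most $N$:
\begin{enumerate}[(a)]
\item $\|1-\psi\|_{L^1}\le2\eta$;
\item $|\int\psi\pi_i\,pp'\,dE|\le\tau\delta\|p\|_{L^2}\|p'\|_{L^2}$;
\item the nonnegative measure $\nu=\psi\pi_iB/\delta$ satisfies $|\int p\,d\nu|\le C_\eta\|p\|_{L^s}$, where $C_\eta=\sqrt{4/\eta+C_0+1}$.
\end{enumerate}
\end{lemma}

The essential feature is that $C_\eta$ depends on neither $N$ nor $\tau$.

\begin{proof}
Parts (a) and (b) hold for every $A$. For (a), use $\E|\phi|^2=D$ and $\E q_A=\eta$. For (b), the integrand is bounded by $(D/\eta)\|p\|_{L^2}\|p'\|_{L^2}$ and has a circuit of size $d^{O(1)}$, so goodness applies.

For (c), we find an $A$ with
\begin{equation}\label{eq:stationary}
\eta\,\lambda_{\max}(\Sigma_A)\le\langle A,\Sigma_A\rangle+1 .
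\end{equation}
Since $\|F\|_1\le1+\delta$, the measure $\cR$ has total variation at most $V=3/\eps$. Start from any $A$, and estimate $\Sigma_A$ to error $1/10$ in operator norm. This either certifies \eqref{eq:stationary} or yields a unit vector $v$ with $\langle\eta vv^T-A,\Sigma_A\rangle\ge1/2$. In the second case consider $\int\psi_{A(\lambda)}\,d\cR$ along the segment $A(\lambda)=(1-\lambda)A+\lambda\eta vv^T$. Its derivative at $0$ is at most $-1/2$. Its second derivative is at most $VD^2$, because $q_A$ and $q_{\eta vv^T}$ lie in $[0,D]$ on the support of the filter. So the step $\lambda=1/(2VD^2)$ lowers it by at least $1/(8VD^2)$. It always lies in $[-V,V]$, so we reach \eqref{eq:stationary} within $16V^2D^2$ steps.

We have $0\le\psi q_A\le1$, $\|u\|_{L^1}\le1$ and $\eps_I\le\delta$. Thus \eqref{eq:residual} and (b) give $\langle A,\Sigma_A\rangle=\int\psi q_A\,d\cR\le3$. By \eqref{eq:stationary}, $\int\psi p^2\,d\cR\le(4/\eta)\|p\|_{L^2}^2$. Using \eqref{eq:residual} again,
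\[
\int p^2\,d\nu\le(4/\eta+\tau)\|p\|_{L^2}^2+\|p^2u\|_{L^1}\le C_\eta^2\|p\|_{L^s}^2 .
\]
Since $\nu$ has mass at most $1$, Cauchy--Schwarz gives (c).
\end{proof}

\subsection{Smoothing with Constant Degree}

The operator $T_\rho$ preserves nonnegativity. We need a finite-degree substitute that nearly does so.

\begin{lemma}\label{lem:smooth}
For all $s\ge2$ and $\rho,\tau\in(0,1)$ there is an operator $\cS=\sum_{j\le N}c_j\Pi_j$, with $c_0=1$ and with $N$ and the real numbers $c_j$ independent of $d$, such that:
\begin{enumerate}[(a)]
\item $\|\cS-T_\rho\|_{L^s\to L^s}\le\tau$;
\item for every $h:\R^d\to[0,1]$, some polynomial $p$ of degree at most $N/2$ has $\|\cS h-p^2\|_{L^s}\le6\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Stein's theorem on symmetric Markov semigroups \cite[Chapter~III, \S2]{Ste70}, the map $z\mapsto T_{e^{-z}}$ extends to a holomorphic family of contractions of $L^s$ on the sector $|\arg z|<\pi/s$. By hypercontractivity, $T_z=\sum_jz^j\Pi_j$ is also holomorphic with norm at most $2$ for $|z|<1/(2\sqrt s)$. So $T_z$ is holomorphic with norm at most $2$ on a thin open rectangle containing $[0,\rho]$, symmetric about the real axis and independent of $d$.

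Let $\varphi$ map the unit disc conformally onto this rectangle, with $\varphi(0)=0$ and $\varphi'(0)>0$. Then $\varphi$ is real on the real axis, and $\rho=\varphi(x)$ for some $x\in(0,1)$. The $j$th Taylor coefficient of $\xi\mapsto T_{\varphi(\xi)}$ has norm at most $2$, and is a real linear combination of $\Pi_0,\dots,\Pi_j$. Only the constant coefficient involves $\Pi_0$. Truncate the series at degree $N$ and evaluate it at $x$. The error is at most $2x^{N+1}/(1-x)$, which proves (a).

For (b), the function $T_\rho h$ is smooth and $(1-\rho^2)^{-1/2}$-Lipschitz. So $v=\sqrt{T_\rho h+\tau}\le\sqrt2$ has gradient bounded by a constant $C'$. The derivative of $X_\alpha$ in $\alpha$ is a standard Gaussian independent of $X_\alpha$. Integrating along the arc gives
\[
\|T_{\cos\theta}v-v\|_{L^{2s}}\le\|v(X_\theta)-v(X_0)\|_{L^{2s}}\le C'\sqrt{2s}\,\theta .
\]
Choose $\theta$ to make this at most $\tau/2$, and apply (a) to $T_{\cos\theta}$ on $L^{2s}$. We get a polynomial $p$ of constant degree with $\|v-p\|_{L^{2s}}\le\tau$. Then $\|v^2-p^2\|_{L^s}\le4\tau$ and $\|\cS h-v^2\|_{L^s}\le2\tau$. Finally, increase $N$ to at least $2\deg p$ by adding zero coefficients.
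\end{proof}

\subsection{The Full Correction Algorithm}

Let $\gamma'=\gamma/(4K)$. We choose the constants in this order. Take $\rho$ from Lemma~\ref{lem:stable}. Take $\eta$ with $C_0(2\eta)^{1/r'}\le\gamma'$, and then $\tau$ with $(C_0+6C_\eta+2)\tau\le\gamma'$. Take $N$ and $\cS$ from Lemma~\ref{lem:smooth}, and finally $b$ from Lemma~\ref{lem:filter}.

\begin{algorithm}[htb]
\begin{algorithmic}[1]
\Function{Correct}{$P_t,\delta,F,\{Q_i\}$}
\For{each reference $Q_i$, in coordinates where it is standard}
\State Find the filter $\psi$ of Lemma~\ref{lem:filter} for $\cR=\pi_i(P_t-F)/\delta$.
\State Compute $g_i=\delta Q_i\sum_{|\mathbf a|\le N}c_{|\mathbf a|}\,\phi_{\mathbf a}\int\psi\phi_{\mathbf a}\,d\cR$, to error $\gamma'\delta$ in $\|\cdot\|_1$.
\EndFor
\State \Return $g=\sum_ig_i$
\EndFunction
\end{algorithmic}
\caption{Filtering and smoothing the residual}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:correct}]
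Let $h:\R^d\to[0,1]$. By \eqref{eq:residual}, the exact $g_i$ satisfies
\[
\frac1\delta\int hg_i=\int\psi\,(\cS h)\,d\cR=\int\psi\,(\cS h)\,u\Go+\int\cS h\,d\nu+\frac1\delta\int\psi\pi_i\,\cS h\,dE .
\]
In the first term, replace $\cS h$ by $T_\rho h$, then replace $\psi$ by $1$, and then use that $T_\rho$ is self-adjoint. This shows that the term differs from $\int hu\Go=\frac1\delta\int h\pi_if$ by at most
\[
C_0\tau+C_0(2\eta)^{1/r'}+\|T_\rho u-u\|_{L^1}\le C_0\tau+2\gamma' .
\]
The third term is at most $2\tau$ in absolute value, by Lemma~\ref{lem:filter}(b). For the second term take $p$ from Lemma~\ref{lem:smooth}(b). Since $\nu\ge0$, Lemma~\ref{lem:filter}(c) gives
\[
\int\cS h\,d\nu\ge\int(\cS h-p^2)\,d\nu\ge-6\tau C_\eta .
\]
When $h=1$ we have $\cS h=1$, and the second term is at most $\frac1\delta\int\pi_i\,dB$. Including the error of computation, we conclude that
\[
\int hg_i\ge\int h\pi_if-4\gamma'\delta,\qquad\int g_i\le\int\pi_if+\int\pi_i\,dB+4\gamma'\delta .
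\]
Sum over $i$, taking $h$ to be the indicator of $\{f>g\}$. This gives the two bounds in the theorem. The last assertion follows from $\|g-f\|_1=\int(g-f)+2\|(f-g)_+\|_1$.
\end{proof}

\section{Compressing a Hypothesis}\label{sec:compress}

From now on fix $L=L(k,2)$ as in Lemma~\ref{lem:onedim}, and put
\[
m=4(2L)^k .
\]
In this section $M^*=\sum_jw_jG_j$ denotes any nonempty sum of at most $k$ Gaussians, with positive weights of total at most $1$. We show that a good hypothesis of any constant degree can be replaced by one of degree $m$.

\begin{theorem}\label{thm:compress}
For every $N$ there are a constant $\Lambda\ge8$ and an algorithm \textsc{Compress} with the following guarantee. Its input is $\delta>0$ and $F\in\cF(k,N)$. Suppose that $\|F-M^*\|_1\le\delta$, and that $w_j\ge\Lambda\delta$ for all $j$. Then, in time $\poly(d/\delta)$ and with high probability, it returns $F'\in\cF(k,m)$ with $\|F'-M^*\|_1\le4\delta$.
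\end{theorem}

\subsection{Locating the Components}

We restrict the generating function and its first two derivatives to a random line. Once constantly many scalars are guessed, the means and covariances are found by least squares.

\begin{lemma}\label{lem:locate}
For every $N$ there are a constant $C$ and an algorithm \textsc{Locate} that, given $F\in\cF(k,N)$ and $\delta\in(0,1]$, lists Gaussians in time $\poly(d/\delta)$. Suppose that $\|F-M^*\|_1\le\delta$. Let $j$ and $0\le\rho<\sigma\le1$ be such that no component has distance from $G_j$ in $(\rho,\sigma)$, and
\[
\lambda:=\sigma^{-L}(\rho+\delta/w_j)\le1/C .
\]
Then with high probability the list contains a Gaussian within $C\lambda$ of $G_j$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:structure}(ii) to $F-M^*$, with $\beta=1/2$. Let $J$ be the group containing $G_j$, and let $F_J$ and $M^*_J$ be the corresponding parts of $F$ and $M^*$. Then $\|F_J-M^*_J\|_1\le2\delta<w_j$, so $F_J$ has at least one term. The algorithm tries all nonempty subsums of $F$, so we may assume that it knows $F_J$. It chooses coordinates in which one Gaussian of $F_J$ is $\Go$. All Gaussians of $J$ are then within a constant distance of $\Go$.

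In $M^*_J$, replace each component within $\rho$ of $G_j$ by $G_j$. The result is $M'=\sum_{l\le k'}w'_lG'_l$, where $G'_1=G_j$, $w'_1\ge w_j$, and the other components are at least $\sigma$ from $G'_1$. Put $f=F_J-M'$ and $\xi=\delta+w'_1\rho$. Then $\|f\|_1\le C\xi$. By \eqref{eq:dual}, Cauchy--Schwarz, Theorem~\ref{thm:structure}(i) and Lemma~\ref{lem:metric}(b), we have $\|f^{[r]}\|_{L^2}\le C\xi$ for $r\le L+2$.

Draw a standard complex Gaussian $y$, and consider the matrix-valued series
\[
W_f(\zeta)=\begin{pmatrix}\cB f&(\nabla\cB f)^T\\ \nabla\cB f&\nabla^2\cB f\end{pmatrix}(\zeta y).
\]
Let $\|W\|_{(L)}$ be the Euclidean norm of all entries of the coefficients of $\zeta^0,\dots,\zeta^L$. For $F_J$ these coefficients are determined by Gaussian moments of constant order, so we can compute them. A homogeneous polynomial $p(y)$ of degree $r$ satisfies $\E|\nabla p|^2=r\|p\|_{L^2}^2$ and $\E\|\nabla^2p\|_F^2=r(r-1)\|p\|_{L^2}^2$. Hence $\E\|W_f\|_{(L)}^2\le C\xi^2$.

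Write $G'_l=\normal(\mu_l,I+S_l)$ and $z_l=z_{G'_l}(y)$. Differentiating $\cB G'_l$ gives $W_{M'}=\sum_lw'_l\Omega_le_{z_l}$, where
\[
\Omega_l(\zeta)=\begin{pmatrix}1&x_l^T\\ x_l&S_l+x_lx_l^T\end{pmatrix},\qquad x_l=\mu_l+\zeta S_ly .
\]
By \eqref{eq:zdist}, Markov's inequality and anti-concentration, with probability at least $1/2$ we have
\[
\|W_f\|_{(L)}\le C\xi,\qquad|z_l|+|S_ly|\le C\ \text{ for all }l,\qquad|z_l-z_1|\ge\sigma/C\ \text{ for }l\ne1 .
\]
Assume this event. The coefficients of each $\Omega_l$ then have bounded Frobenius norm.

The algorithm tries every $k'\le k$ and all $\hat z_1,\dots,\hat z_{k'}$ in a $\delta$-net of the ball of radius $C$ in $\CC^2$. For each choice it finds, by least squares, matrix polynomials $\hat\Omega_l$ of degree at most $2$ that minimize $\|W_{F_J}-\sum_l\hat\Omega_le_{\hat z_l}\|_{(L)}$.

Consider a choice with $|\hat z_l-z_l|\le\delta$ for all $l$. The candidate $(w'_l\Omega_l)_l$ has objective at most $C\xi$. Hence the minimizer satisfies
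\[
\Big\|\sum_l(\hat\Omega_l-w'_l\Omega_l)e_{\hat z_l}\Big\|_{(L)}\le C\xi .
\]
Since $\delta\le\lambda\sigma$ and $\lambda$ is small, $\hat z_1$ is still $\Omega(\sigma)$ away from the other $\hat z_l$. Apply Lemma~\ref{lem:onedim} to each matrix entry, square, and sum. This gives
\[
\|\hat\Omega_1(0)-w'_1\Omega_1(0)\|_F\le C\sigma^{-L}\xi\le C\lambda w'_1 .
\]
The matrix $\Omega_1(0)=\Gamma_{G_j}-\diag(0,I)$ has bounded Frobenius norm and top left entry $1$. So take the symmetrized real part of $\hat\Omega_1(0)$, divide it by its top left entry, and add $\diag(0,I)$. The result is within $C\lambda$ of $\Gamma_{G_j}$ in Frobenius norm. As $\Gamma_{G_j}\succeq I/C$ and $\lambda$ is small, it is positive definite. It therefore equals $\Gamma_Q$ for a Gaussian $Q$ within $C\lambda$ of $G_j$.

The algorithm lists every Gaussian obtained in this way. Repeating with independent $y$ amplifies the success probability.
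\end{proof}

\subsection{The Full Compression Algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:compress}]
Run \textsc{Locate}. Fix $j$, and put $\eta=\delta/w_j\le1/\Lambda$ and $\rho_i=\eta^{(2L)^{-i}}$ for $0\le i\le k$. One of the $k$ intervals $(\rho_i,\rho_{i+1})$ contains no distance from $G_j$ to another component. Take $\rho=\rho_i$ and $\sigma=\rho_{i+1}$. Then $\sigma^{-L}=\rho^{-1/2}$, and so $\lambda\le2\sqrt\rho\le2\eta^{4/m}$.

If $\Lambda$ is large, the list therefore contains a $Q_j$ within $C\eta^{4/m}$ of $G_j$. By Lemma~\ref{lem:near}(b), some $h_j$ of degree at most $m$ satisfies
\[
\|w_jG_j-h_jQ_j\|_1\le Cw_j\eta^2\le C\delta/\Lambda\le\delta/k .
\]
Thus $\|F-\sum_jh_jQ_j\|_1\le2\delta$.

It remains to find such a fit. For each $k$-tuple from the list, let $\mathcal V$ be the span of $F$ and all $hQ_j$ with $\deg h\le m$. Let $\Gb$ be the average of the Gaussians involved. Draw $n'$ points from $\Gb$, and for $v\in\mathcal V$ let $\|v\|'$ be the empirical mean of $|v|/\Gb$. By Theorem~\ref{thm:structure}(i), the functions $v/\Gb$ with $\|v\|_1\le1$ lie in a ball of constant radius in $L^2(\Gb)$. Symmetrization and contraction then give
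\[
\E\sup_{v\in\mathcal V,\ \|v\|_1\le1}\big|\|v\|'-\|v\|_1\big|\le C\sqrt{\dim\mathcal V/n'} .
\]
So for polynomial $n'$, with high probability $0.9\|v\|_1\le\|v\|'\le1.1\|v\|_1$ on all of $\mathcal V$.

Minimizing $\|F-\sum_jh_jQ_j\|'$ over the $h_j$ is a linear program, which we solve to accuracy $\delta/10$. Return the best fit $F'$ over all tuples. Then $\|F'-F\|_1\le2.3\delta/0.9\le3\delta$, and the theorem follows.
\end{proof}

\section{Tracking the Heavy Components}\label{sec:track}

We now fix a grid of times. Let $c>0$ be a small absolute constant, and start at $t_0=(d\kappa/(c\eps))^2$. Multiply repeatedly by $e^{-c\eps/\sqrt d}$ until the time is below $c\eps/(\kappa\sqrt d)$, and finish with $t=0$. The grid has $\poly(d,1/\eps,\log\kappa)$ points. Note that
\[
\dist(G_{j,t},G_{j,t'})=\|\log(\Sigma_j+tI)-\log(\Sigma_j+t'I)\|_F .
\]
By Lemma~\ref{lem:metric}, each component moves by at most $1$ in $\dist$, and by at most $\eps$ in $\|\cdot\|_1$, between consecutive times. The same two bounds hold between $G_{j,t_0}$ and $\normal(0,t_0I)$.

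\begin{theorem}\label{thm:track}
For every $k$ there are constants $b,C_1$ and a polynomial-time algorithm \textsc{Track} with the following guarantee. Given a $b$-good sample, with high probability it returns for every grid time $t$ a hypothesis $F_t\in\cF(k,m)$ with $\|F_t-M^{[k]}_t\|_1\le C_1\eps$.
\end{theorem}

We use the minimum distance estimate \cite{DL01}, in a form that allows signed candidates.

\begin{lemma}\label{lem:select}
Let the sample be $b$-good, for a large constant $b$. Given a list of functions in $\cF(k,m)$, one of which is within $\delta\in[\eps,2]$ of $M_t^{[k]}$ in $\|\cdot\|_1$, we can select one within $O(\delta)$, in polynomial time and with high probability. The value of $\delta$ need not be known.
\end{lemma}

\begin{proof}
Consider the sets $A=\{F>F'\}$ for all pairs of candidates. By goodness, $|P_t(A)-M_t^{[k]}(A)|\le2\eps$. Estimate each $\int_AF$ to error $\eps\|F\|_1/4$. Score $F$ by its largest estimated discrepancy from $P_t(A)$, and return a candidate $F$ of least score. The good candidate $F^*$ has $\|F^*\|_1\le3$ and score at most $4\delta$. Using the sets $\{F>F^*\}$ and $\{F^*>F\}$,
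\[
\|F-F^*\|_1\le16\delta+\tfrac\eps2\big(\|F\|_1+\|F^*\|_1\big)\le19\delta+\tfrac14\|F-F^*\|_1 .\qedhere
\]
\end{proof}

Let $R$ be the constant of Theorem~\ref{thm:structure} for $\cF(2k,m)$ and $\beta=1/2$. Let $N$ be given by Theorem~\ref{thm:correct} for $K=k$, this $R$, and accuracy $1/48$. Let $\Lambda$ be given by Theorem~\ref{thm:compress} for this $N$. Put $\delta_i=32\eps(16k\Lambda)^i$. We may assume $\delta_k\le1$, since otherwise $F_t=0$ satisfies the theorem.

\begin{algorithm}[htb]
\begin{algorithmic}[1]
\Function{Track}{sample, $\eps,\kappa$}
\For{$i=0,\dots,k$}
\State $F\gets\normal(0,t_0I)$
\For{each grid time $t$, in decreasing order}
\State $g\gets\textsc{Correct}(P_t,2\delta_i,F,\text{the Gaussians of }F)$
\State $F\gets\textsc{Compress}(\delta_i/4,F+g)$, and record $F_{t,i}=F$
\EndFor
\EndFor
\State \Return for each $t$ the hypothesis selected by Lemma~\ref{lem:select} from $F_{t,0},\dots,F_{t,k}$
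\EndFunction
\end{algorithmic}
\caption{Following the heat flow}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:track}]
The $k+1$ intervals $[\delta_i/(16k),\Lambda\delta_i)$ are disjoint, so one of them contains no weight $w_j$. Fix this $i$, and put $\delta=\delta_i$ and $I=\{j:w_j\ge\Lambda\delta\}$. The weights outside $I$ sum to at most $\delta/16$. So $I$ is nonempty, and \eqref{eq:epsI} gives $\eps_I\le2\eps+\delta/16\le\delta/8$.

We show by induction that $\|F_{t,i}-M^I_t\|_1\le\delta$. At the start of the step for time $t$ we have $\|F-M_t^I\|_1\le2\delta$. In the first step this holds because the distance is at most $2\eps+\delta/16$. Later it follows from the induction hypothesis and the choice of grid.

Apply Theorem~\ref{thm:structure}(ii) to $M^I_t-F$. Every group has norm at most $4\delta$, whereas a group with no term of $F$ would have norm at least $\Lambda\delta$. So each $G_{j,t}$ with $j\in I$ is within $R$ of a Gaussian of $F$. Theorem~\ref{thm:correct} therefore gives $F+g\in\cF(k,N)$ and
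\[
\|F+g-M^I_t\|_1\le\delta/8+3\cdot2\delta/48=\delta/4 .
\]
Theorem~\ref{thm:compress} completes the induction.

Thus $\|F_{t,i}-M_t^{[k]}\|_1\le2\delta_k$, and Lemma~\ref{lem:select} proves the theorem. For other values of $i$ the hypotheses of the subroutines may fail. If a run fails or exceeds the time bound valid for the correct $i$, we stop it and set its remaining outputs to $0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:proper}]
We may assume $C_1\eps\le1$. Run \textsc{Locate} on $F_0$ with $\delta=C_1\eps$, and add $\Go$ to the list. By Lemma~\ref{lem:metric}(c), the components are at distance $\Omega(\sigma)$ from each other. So Lemma~\ref{lem:locate} applies with $\rho=0$. For each $j$, either $w_j\le C\sigma^{-L}\eps$, or the list contains a $Q_j$ with $w_j\|Q_j-G_j\|_1\le C\sigma^{-L}\eps$. Form all mixtures of $k$ listed Gaussians whose weights are multiples of $1/\lceil1/\eps\rceil$. One of them is within $C\sigma^{-L}\eps$ of $M_0^{[k]}=(1-\eps)M$. Now apply Lemma~\ref{lem:select}.
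\end{proof}

\section{The General Algorithm}\label{sec:full}

The error $C_1\eps$ of \textsc{Track} comes from treating light components as outliers. We now follow these components too.

\subsection{List Decoding}

\begin{theorem}[Ivkov and Kothari \cite{IK22}]\label{thm:IK}
For every $\alpha>0$ there are constants $C,K'$ and $c>0$, and an algorithm with the following guarantee. Its input is obtained from $n'\ge d^C$ independent samples of a Gaussian $G$ by replacing any $(1-\alpha)n'$ of them. It outputs at most $K'$ Gaussians. With probability at least $0.99$, one of them is within total variation distance $1-c$ of $G$. The running time is polynomial in $n'$ and in the bit lengths of the input and of the covariance of $G$.
\end{theorem}

Our targets $G_{j,t}$ are $\poly(d\kappa/\eps)$-bounded. Rounding their parameters changes them negligibly, and input points far outside their range can be replaced by $0$. So the bit lengths are $\poly(d,\log(\kappa/\eps))$.

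\begin{corollary}\label{cor:list}
For every $\alpha>0$ there are constants $K_0,R_0$ and a polynomial-time algorithm \textsc{ListDecode} that, given samples from any distribution $\mathcal D$, outputs at most $K_0$ Gaussians. For each fixed $G_{j,t}$ with $\dtv(G_{j,t},\mathcal D)\le1-\alpha$, with high probability one of them is within $R_0$ of $G_{j,t}$.
\end{corollary}

\begin{proof}
Couple $n'$ samples from $\mathcal D$ optimally with samples from $G_{j,t}$. With probability $0.99$ they agree in at least $\alpha n'/2$ places. Run the algorithm of Theorem~\ref{thm:IK} with parameter $\alpha/2$, and discard singular outputs. By Lemma~\ref{lem:metric}(c), with probability $0.9$ some output is within a constant $R'$ of $G_{j,t}$.

To amplify, pool the outputs of $\ell$ independent runs. Keep those that are within $2R'$ of at least $\ell/2$ pooled outputs, and return a maximal subset at mutual distances above $4R'$. The balls of radius $2R'$ around its members are disjoint, so it has at most $2K'$ members. If at least half the runs succeed, one member is within $5R'$ of $G_{j,t}$.
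\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Assume $\gamma\le1/10$. We prove the bound $(1+6\gamma)\eps$, which suffices after rescaling $\gamma$. Put
\[
\delta=(C_1+2)\eps,\qquad\beta=\frac{\gamma}{4k(C_1+2)},\qquad\alpha=\frac{\beta}{3k}.
\]
Let $R_1$ be the constant of Theorem~\ref{thm:structure} for $\cF(2k,m)$ and this $\beta$. Let $K_0,R_0$ be given by Corollary~\ref{cor:list} for this $\alpha$. We use \textsc{Correct} with $K=2k+K_0$, $R=R_0+R_1+1$ and accuracy $\beta$. Finally, take $b$ large enough for all subroutines and for $2^{-b}\le\gamma$. By Lemma~\ref{lem:good}, we may assume that the sample is $b$-good.

\begin{algorithm}[htb]
\begin{algorithmic}[1]
\Function{LearnMixture}{sample, $\eps,\kappa$}
\State $(F_t)_t\gets\textsc{Track}(\text{sample},\eps,\kappa)$, and $\cL\gets\{\normal(0,t_0I)\}$
\For{each grid time $t$, in decreasing order}
\State $g\gets\textsc{Correct}(P_t,\delta,F_t,\cL\cup\{\text{Gaussians of }F_t\})$
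\State $\cL\gets\textsc{ListDecode}(\text{approximate samples from }g_+/\|g_+\|_1)\cup\{\text{Gaussians of }F_t\}$
\EndFor
\State \Return the density $H$ proportional to $(F_0+g)_+$
\EndFunction
\end{algorithmic}
\caption{Learning a mixture to optimal error}
\end{algorithm}

Let $I=\{j:w_j\ge\gamma\eps/k\}$, so that $w_j\ge4\beta\delta$ for $j\in I$. By \eqref{eq:epsI}, $\eps_I\le(1+2\gamma)\eps\le\delta$. By Theorem~\ref{thm:track}, the error $f=M^I_t-F_t$ satisfies $\|f\|_1\le\delta$ at every time $t$.

\begin{lemma}\label{lem:invariant}
At the start of the step for time $t$, each $G_{j,t}$ with $j\in I$ is within $R$ of a member of $\cL$.
\end{lemma}

\begin{proof}
This holds at $t_0$. Suppose that it holds at $t$. Theorem~\ref{thm:correct} then gives $\|(f-g)_+\|_1\le\beta\delta$ and $\|g\|_1\le3\delta$. Components move by at most $1$ per step. So it suffices to show that each $G_{j,t}$ with $j\in I$ is within $R_0+R_1$ of the new list.

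Apply Theorem~\ref{thm:structure}(ii) to $f$, and let $J$ be the group containing $G_{j,t}$. If $J$ contains a term of $F_t$, we are done. Otherwise $f_J=\sum_{l\in J}w_lG_{l,t}$, and its mass is between $4\beta\delta$ and $2\delta$. Moreover,
\[
\int(f_J-g_+)_+\le\int_{A_J^c}f_J+\int_{A_J}|f-f_J|+\|(f-g)_+\|_1\le2\beta\delta ,
\]
because the first two terms sum to at most $\sum_{J'}\int_{A_{J'}^c}|f_{J'}|$. Hence $\int\min(f_J,g_+)\ge2\beta\delta$, and some $l\in J$ has $\int\min(w_lG_{l,t},g_+)\ge2\beta\delta/k$. Both $w_l$ and $\|g_+\|_1$ are at most $3\delta$, so
\[
\int\min\big(G_{l,t},\ g_+/\|g_+\|_1\big)\ge\frac{2\beta}{3k}=2\alpha .
\]

We sample by rejection. Draw $x$ from the average $\Gb$ of the references, and accept it with probability $\min\{1,g_+(x)/(T\delta\Gb(x))\}$. By Theorem~\ref{thm:structure}(i), this truncation removes mass at most $C\delta/T$ from $g_+$, whereas $\|g_+\|_1\ge2\beta\delta$. Take $T$ to be a large constant, and return $0$ after a sufficiently large constant number of rejections. The resulting distribution is within $\alpha$ of $g_+/\|g_+\|_1$ in total variation.

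By Corollary~\ref{cor:list}, the new list contains a Gaussian within $R_0$ of $G_{l,t}$. Since $l\in J$, that Gaussian is within $R_0+R_1$ of $G_{j,t}$.
\end{proof}

So Theorem~\ref{thm:correct} applies at time $0$. The function $F=F_0+g$ satisfies
\[
\|(M^I_0-F)_+\|_1\le\gamma\eps,\qquad\int F\le(1-\eps)+\eps_I+\gamma\eps\le1+3\gamma\eps .
\]
The first bound shows that the negative part of $F$ has mass at most $\gamma\eps$, so $\int F_+\le1+4\gamma\eps$. Since $M\ge M^I_0$, it also gives $\int\min(M,F_+)\ge\int M_0^I-\gamma\eps\ge1-\eps-2\gamma\eps$. Therefore
\[
1-\dtv(H,M)=\int\min(M,H)\ge\frac{1-\eps-2\gamma\eps}{1+4\gamma\eps}\ge1-(1+6\gamma)\eps .
\]
There are polynomially many grid times, and each step takes polynomial time. The sample is good with probability $0.99$, and the subroutines can be made to succeed together with probability $0.99$. This proves Theorem~\ref{thm:main}. Rejection sampling as above also samples from $H$ to any inverse polynomial accuracy. \qed

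\appendix

\section{A Lower Bound on the Error}\label{app:lb}

\begin{lemma}
Let $k\ge4$ and $\eps\le1/k$. For any sample size, no estimator achieves total variation error at most $(1-3/k)\eps$ with probability $0.9$ on $\eps$-corrupted samples from every mixture of $k$ Gaussians.
\end{lemma}

\begin{proof}
Take Gaussians $G_1,\dots,G_k$ with identity covariance, and let $A_1,\dots,A_k$ be the Voronoi cells of their means. Terms $o(1)$ below vanish as the means move apart. Put $P=\frac1k\sum_iG_i$ and $M_i=(P-\eps G_i)/(1-\eps)$. Each $M_i$ is a mixture of $k$ Gaussians, and $P=(1-\eps)M_i+\eps G_i$.

Run the estimator on $n$ independent samples from $P$. For each $i$, with probability at least $1/2$ at most $\eps n$ of them come from the term $\eps G_i$. Conditioned on this, they form an $\eps$-corrupted sample from $M_i$. So the output is accurate for $M_i$ with probability at least $0.45$. Hence some output $H$ is accurate for every $M_i$ with $i$ in a set $S$ of size $s\ge0.45k$.

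Put $\eps'=\eps/(1-\eps)$ and $x_l=\frac1{k(1-\eps)}-H(A_l)$. Then $M_i(A_l)-H(A_l)=x_l-\eps'\mathbf 1[l=i]+o(1)$. Choose $i\in S$ with the least $x_i$. If $x_i\le\eps'/s$, test on the set $A_i$. Otherwise test on $\bigcup_{l\in S\setminus\{i\}}A_l$. In both cases
\[
\dtv(H,M_i)\ge(1-1/s)\eps'-o(1)>(1-3/k)\eps ,
\]
a contradiction.
\end{proof}

\section{Omitted Proofs from Section~\ref{sec:prelims}}\label{app:prelims}

\subsection{Proof of Lemma~\ref{lem:good}}

Attach to each inlier its noise vector and the index of its component. This gives at least $n/2$ independent, identically distributed triples $(X,Z,j)$. The quantity $\int h\,dE$ is $1-\eps$ times the deviation of the empirical mean of $\mathbf 1[j\in I]\,h(X+\sqrt t\,Z)$ from its expectation.

Fix $I$ and the shape of the circuit, and regard its constants and $\sqrt t$ as parameters. By the Karpinski--Macintyre bound \cite[Theorem~8.14]{AB99}, a class of sets defined by $W$ real parameters and $T$ operations of the allowed kinds has VC dimension $O(W^2T^2)$. So the superlevel sets of these functions form a class of VC dimension $d^{O(1)}$. There are $2^{d^{O(1)}}$ choices of shape and of $I$. The VC inequality and a union bound show that, with probability $0.99$, all superlevel sets have deviation at most $d^{O(1)}/\sqrt n$. Integrating over levels in $[-1,1]$ proves the lemma. \qed

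\subsection{Proof of Lemma~\ref{lem:metric}}

For (a), the spectra of $\Gamma_G$ and $\Gamma_{G'}$ lie in $[e^{-R},e^R]$, and $|\log\lambda|$ is comparable to $|\lambda-1|$ on $[e^{-2R},e^{2R}]$. This compares the first two quantities. The comparison with the third follows because $\mu$ and $\mu'$ are bounded.

For the other parts, rotate so that $I+S=\diag(\lambda_i)$. Whenever all $1+a-a\lambda_i$ are positive, Gaussian integration gives
\[
\log\int G^{1+a}\Go^{-a}=\sum_i\Big(\frac{a(1+a)\mu_i^2}{2(1+a-a\lambda_i)}-\frac a2\log\lambda_i-\frac12\log(1+a-a\lambda_i)\Big).
\]
Suppose that $\dist(G,\Go)\le R$, and that $a$ is either a small positive constant or $-1/2$. The $\lambda_i$ are bounded above and below, and the terms linear in $\lambda_i-1$ cancel. So the sum is $O(|\mu|^2+\|S\|_F^2)$. This proves the first claim of (b). The second follows from H\"older's inequality and hypercontractivity.

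For (c) we may take $G'=\Go$. If $\dist(G,\Go)\le1$, the case $a=-1/2$ gives
\[
\|G-\Go\|_1^2\le8\Big(1-\int\sqrt{G\Go}\Big)\le C\dist(G,\Go)^2 .
\]
For larger distances the bound is trivial. Finally, for an arbitrary $G$ the case $a=-1/2$ reads
\[
-\log\int\sqrt{G\Go}=\sum_i\Big(\frac{\mu_i^2}{4(1+\lambda_i)}+\frac12\log\cosh\frac{\log\lambda_i}2\Big).
\]
Since $\min(G,\Go)\le\sqrt{G\Go}$, a positive lower bound on the overlap bounds $\|\log(I+S)\|_F$, and then $|\mu|$, independently of $d$. Now
\[
\dist(\Go,G)\le\dist(\Go,\normal(\mu,I))+\|\log(I+S)\|_F ,
\]
and the first term is a continuous function of $|\mu|$ alone. So the distance is bounded as well, which proves that $\omega(R)\to0$. \qed

\end{document}
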